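\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\def\bbC{\mathbb{C}}
\def\bbD{\mathbb{D}}
\def\bbT{\mathbb{T}}
\def\bbZ{\mathbb{Z}}
\def\GG{{\mathcal G}}
\def\XX{{\mathcal X}}
\def\bL{\mathbf{L}}
\def\bS{\mathbf{S}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\title[The $SU(2)$ nonlinear Fourier transform]{The range and the fibers of the $SU(2)$ nonlinear Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $SU(2)$ nonlinear Fourier transform sends a square summable sequence on $\bbZ$ to a pair $(a,b)$ of functions on the circle such that $|a|^2+|b|^2=1$, while $\bar a$ belongs to $H^\infty$ and is positive at the origin. It is known how to invert the transform when $\bar a$ is outer, and for special data such as rational ones. We prove that every pair with the above properties is a transform, and that its preimages are parametrized by the invertible fractions of $H^\infty$ modulo the inner factor of $\bar a$. As a consequence, the focusing Ablowitz--Ladik equation is linearized by a bijection defined on the whole of $\ell^2(\bbZ)$.
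\end{abstract}

\maketitle

\section{Introduction}

To make use of a transform, one has to know which objects it produces and how much it forgets. For Fourier series both questions are answered by the Plancherel theorem: each square integrable function on the circle comes from exactly one square summable sequence.

The nonlinear Fourier transforms are obtained by replacing the sum $\sum F_nz^n$ with an ordered product of $2\times2$ matrices. When these matrices belong to $SU(1,1)$, Tao and Thiele~\cite{TT} have determined the range of the transform on $\ell^2(\bbZ)$ and have analysed its lack of injectivity. When they belong to $SU(2)$, one obtains the scattering transform of the focusing Ablowitz--Ladik lattice~\cite{AL,APT}, whose $\ell^2$ theory was initiated by Tsai~\cite{Ts}. This second transform has attracted much attention since it was recognized in~\cite{AMT} as the map underlying quantum signal processing.

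The $SU(2)$ transform of a sequence is a pair $(a,b)$, in which the conjugate $a^*$ of $a$ is a bounded analytic function. For sequences supported on a half line, Tsai proved injectivity and found the range. On the whole line he showed that injectivity fails, and he studied reflectionless and rational data. Later work has concentrated on the case when $a^*$ is outer. Existence and uniqueness of a preimage were obtained in this case by Alexis, Mnatsakanyan and Thiele~\cite{AMT} for $\|b\|_\infty<1/\sqrt2$, and without restriction on the size of $b$ by Alexis, Lin, Mnatsakanyan, Thiele and Wang~\cite{ALMTW}. The recent matrix valued inversion theorem of~\cite{ABOT} also assumes outerness, as do the $\ell^1$ estimates for the inverse in~\cite{Mn}. Classical inverse scattering allows an inner factor, but it requires decay of the sequence and usually assumes that $a^*$ has finitely many zeros, none of them on the circle~\cite{APT}. For the continuous problem with decaying potentials, the restrictions on the zeros were removed by Zhou~\cite{Zh}.

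There remains the basic problem of finding the range of the transform on $\ell^2(\bbZ)$, together with all the preimages of a given pair; to our knowledge, it has been open for general data. It is solved in Theorem~\ref{th:main}. The obvious necessary conditions on $(a,b)$ turn out to be sufficient. The information lost by the transform is one fraction $u/v$ of bounded analytic functions, taken modulo the inner factor $\theta$ of $a^*$, with $u$ and $v$ coprime to $\theta$; this fraction can be prescribed at will. No assumption is made on $\theta$, which may have infinitely many zeros, of any multiplicities, as well as a singular part.

The approach has parallels in the work of Mashreghi and Timotin~\cite{MT} on nonextreme de Branges--Rovnyak spaces. They study a row of two analytic functions, of norm one on the circle, by testing it in a variable direction $\xi\in\bbC^2$ and by attaching a shift to the corresponding model; outerness is then expressed by the maximality of that shift. A sequence on $\bbZ$ gives two such rows, one for each half line. We test both in the same direction, and we describe the position of the associated shift inside a maximal one. Other ingredients are classical. In particular, the matrix that we factor is that of the Riemann problem of soliton theory, where finitely many zeros are inserted by means of Blaschke--Potapov factors~\cite{FT}.

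After the preliminaries in Section~2, the problem is restated in Section~3 in terms of analytic matrices. Section~4 associates a fraction to each sequence, and Section~5 carries out the opposite construction. The main theorem is in Section~6, along with an inversion formula and a continuity property. Section~7 applies it to the Ablowitz--Ladik equation. Section~8 makes the fibers explicit in two situations, one of them being that of quantum signal processing.

\section{Preliminaries}

\subsection{General notations}

The spaces $L^p$ and $H^p$ are taken with respect to normalized Lebesgue measure $m$ on the unit circle $\bbT$, and functions in $H^p$ are identified with their extensions to the disc $\bbD$. The elements of $H^2(\bbC^2)$ are written as columns. A star denotes the pointwise adjoint on $\bbT$; thus $f^*=\bar f$ for a scalar function, and if $f^*\in H^p$, then $f^*(\lambda)$ is the value at $\lambda$ of its analytic extension. We also put $\tilde f(z)=\overline{f(\bar z)}$, entrywise in the case of matrices.

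An \emph{analytic matrix} is a $2\times2$ matrix with entries in $H^\infty$; it is \emph{inner} if it is unitary almost everywhere on $\bbT$. The adjugate of $M$ is $\adj M$, so that $M\adj M=(\det M)I$. We will use the following standard facts (see~\cite{He,WM} for the first three).

\begin{itemize}
\item[(F1)] (Smirnov) If $f\in H^2$, $o$ is outer and $f/o\in L^2$, then $f/o\in H^2$.

\item[(F2)] (Beurling--Lax) A closed subspace of $H^2(\bbC^2)$ that is invariant under multiplication by $z$ and contains $\theta H^2(\bbC^2)$, for some scalar inner $\theta$, has the form $\Psi H^2(\bbC^2)$ with $\Psi$ an inner matrix.

\item[(F3)] (Wiener--Masani) If $W\ge0$ is a bounded $2\times2$ matrix function on $\bbT$ and $\log\det W\in L^1$, then $W=MM^*$ for an analytic matrix $M$ with outer determinant.

\item[(F4)] (Gram--Schmidt) For each invertible constant matrix $X$ there is a unique unitary $U$ such that $XU$ is upper triangular with positive diagonal.
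\end{itemize}

\subsection{Fractions modulo an inner function}

Let $\theta$ be inner. We write $f\equiv g \pmod\theta$ if $\theta$ divides $f-g$; for vectors this is meant entrywise. Two functions are \emph{coprime} if they have no nonconstant common inner divisor. We use freely the arithmetic of inner functions~\cite{Be}, in particular the cancellation rule: if $v$ is coprime to $\theta$ and $vf\equiv0\pmod\theta$, then $f\equiv0\pmod\theta$.

Consider the pairs $(u,v)$ of functions in $H^\infty$ such that both $u$ and $v$ are coprime to $\theta$. Identify $(u,v)$ with $(u',v')$ when
\[
uv'\equiv u'v\pmod\theta .
\]
By the cancellation rule this is an equivalence relation. The class of $(u,v)$ is denoted by $u/v$, and the set of all classes by $\GG_\theta$. It is an abelian group under the usual multiplication of fractions; in fact it is the group of units of Sarason's local Smirnov class~\cite{Sa}, taken modulo $\theta$.

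If $\theta$ is constant, then $\GG_\theta$ has one element. Otherwise, distinct nonzero constants give distinct elements of $\GG_\theta$. We will always have $\theta(0)>0$, so that $z$ defines an element of $\GG_\theta$.

\subsection{The nonlinear Fourier transform}

For functions $a,b$ on $\bbT$ we write
\[
[a,b]=\begin{pmatrix}a&b\\-b^*&a^*\end{pmatrix};
\qquad\text{then}\quad [a,b]\,[c,d]=[ac-bd^*,\,ad+bc^*].
\]
Let $\bL$ be the set of pairs $(a,b)$ of measurable functions such that
\[
|a|^2+|b|^2=1\ \text{a.e.},\qquad a^*\in H^\infty,\qquad a^*(0)>0.
\]
Given $F=(F_n)\in\ell^2(\bbZ)$, put
\[
G_n=(1+|F_n|^2)^{-1/2}\,[1,F_nz^n].
\]
The next result is due to Tsai~\cite{Ts}; a self-contained account is given in~\cite{AMT}.

\begin{theorem}\label{th:tsai}
As $N\to\infty$, the products $G_0G_1\cdots G_N$ and $G_{-N}\cdots G_{-2}G_{-1}$ converge in $L^2$. Denote their limits by $[a_+,b_+]$ and $[a_-,b_-]$ respectively.
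\begin{enumerate}
\item The map $(F_n)_{n\ge0}\mapsto(a_+,b_+)$ is a bijection from $\ell^2(\bbZ_{\ge0})$ onto the set of pairs in $\bL$ for which $b_+\in H^\infty$ and $a_+^*,b_+$ are coprime.
\item The map $(F_n)_{n<0}\mapsto(a_-,b_-)$ is a bijection from $\ell^2(\bbZ_{<0})$ onto the set of pairs in $\bL$ for which $b_-^*\in zH^\infty$ and $a_-^*,b_-^*$ are coprime.
\end{enumerate}
\end{theorem}

The \emph{nonlinear Fourier transform} of $F$ is the pair $(a,b)$ defined by
\[
[a,b]=[a_-,b_-]\,[a_+,b_+],
\]
that is,
\begin{equation}\label{eq:product}
a^*=a_+^*a_-^*-b_+b_-^*,\qquad b=a_+^*b_-+b_+a_-.
\end{equation}
It belongs to $\bL$. Expanding finite products and passing to the limit, one gets
\begin{equation}\label{eq:values at 0}
a^*(0)=\prod_{n\in\bbZ}(1+|F_n|^2)^{-1/2},\qquad F_0=\frac{b_+(0)}{a_+^*(0)}.
\end{equation}

If $(a,b)\in\bL$, then $b$ satisfies the Szeg\H{o} condition
\begin{equation}\label{eq:szego}
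|b|\le1\ \text{a.e.},\qquad \log(1-|b|^2)\in L^1 .
\end{equation}
For such $b$, let $o_b$ be the outer function with $|o_b|^2=1-|b|^2$ and $o_b(0)>0$. Then
\[
a^*=\theta o_b,
\]
where $\theta$ is inner and $\theta(0)>0$. Conversely, any $b$ satisfying~\eqref{eq:szego} and any such $\theta$ determine an element of $\bL$. Throughout the paper $a$, $b$ and $\theta$ are related in this way.

\section{A functional reformulation}

The four analytic functions given by Theorem~\ref{th:tsai} can be arranged in an analytic matrix
\[
M_F=\begin{pmatrix}a_+^*&b_+\\ b_-^*&a_-^*\end{pmatrix}.
\]
The first row of an analytic matrix will be denoted by $r_+$, and the second by $r_-$. We also define
\[
W_b=\begin{pmatrix}1&b\\ b^*&1\end{pmatrix}.
\]

\begin{theorem}\label{th:reformulation}
For $(a,b)\in\bL$ and an analytic matrix $M$, the following are equivalent:
\begin{enumerate}
\item $M=M_F$ for some $F\in\ell^2(\bbZ)$ whose transform is $(a,b)$.
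\item $M$ has the properties:

\smallskip
{\bf (M1)} $MM^*=W_b$ a.e.;

{\bf (M2)} $\det M=a^*$;

{\bf (M3)} $M(0)$ is upper triangular with positive diagonal;

{\bf (M4)} the two entries of each row of $M$ are coprime.
\end{enumerate}
The sequence $F$ in (1) is determined by $M$.
\end{theorem}

\begin{proof}
By Theorem~\ref{th:tsai}, the map $F\mapsto M_F$ is a bijection from $\ell^2(\bbZ)$ onto the set of analytic matrices that satisfy (M3) and (M4) and whose rows have norm one a.e. The right hand sides in~\eqref{eq:product} are $\det M_F$ and $r_+r_-^*$. So the transform of $F$ is $(a,b)$ precisely when (M1) and (M2) hold.
\end{proof}

Rows of norm one with coprime entries are the objects studied in~\cite{MT}, where they occur as characteristic functions of contractions with defect indices $2$ and $1$. Condition (M4) is the analytic form of condition (C3) of that paper.

When $a^*$ is outer, (M4) follows from (M2), and a solution is provided by (F3) and (F4). This is the case settled in~\cite{ALMTW}. In general one has to put the factor $\theta$ into the determinant without letting any part of it divide a row. We first find out what distinguishes two solutions from each other.

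\section{The norming fraction}

A row with coprime entries need not have an outer linear combination; see \cite[Example 4.2]{MT}. For our purposes it is enough that some combination be coprime to one given inner function. This can always be achieved, by a well known argument from the theory of Jordan models (see~\cite{Be}).

\begin{lemma}\label{le:direction}
Suppose $f_1,f_2\in H^\infty$ are coprime and $\theta$ is inner, with $\theta(0)\ne0$. Then $f_1+tf_2$ is coprime to $\theta$ for all but countably many $t\in\bbC$.
\end{lemma}

\begin{proof}
Let $\varphi_t$ be the greatest common inner divisor of $\theta$ and $f_1+tf_2$. If $s\ne t$, a common inner divisor of $\varphi_s$ and $\varphi_t$ divides $f_1$ and $f_2$, and is therefore constant. Hence $\prod_{t\in E}\varphi_t$ divides $\theta$ for each finite set $E$, which gives
\[
\prod_{t\in E}|\varphi_t(0)|\ge|\theta(0)|>0.
\]
So $|\varphi_t(0)|=1$, that is, $\varphi_t$ is constant, for all but countably many $t$.
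\end{proof}

Since the determinant of $M_F$ vanishes modulo $\theta$, one expects its rows to be proportional modulo $\theta$. The next lemma makes this precise.

\begin{lemma}\label{le:norming}
Let $F\in\ell^2(\bbZ)$ have transform $(a,b)$, and let $r_+,r_-$ be the rows of $M_F$. There is a unique $\gamma\in\GG_\theta$ that has a representative $u/v$ with
\begin{equation}\label{eq:congruence}
v\,r_-\equiv u\,r_+\pmod\theta .
\end{equation}
Every representative of $\gamma$ satisfies~\eqref{eq:congruence}.
\end{lemma}

\begin{proof}
By (M4) and Lemma~\ref{le:direction}, we can choose a column $\xi=(1,t)^T$ such that $v=r_+\xi$ and $u=r_-\xi$ are both coprime to $\theta$. Direct computation gives
\[
v\,r_--u\,r_+=(\det M_F)\,(-t,1),
\]
and~\eqref{eq:congruence} follows from (M2).

If $v'r_-\equiv u'r_+$, then multiplying on the right by $\xi$ we get $v'u\equiv u'v$; this proves uniqueness. Finally, if $u'/v'=u/v$, then
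\[
v(v'r_--u'r_+)\equiv(uv'-u'v)r_+\equiv0\pmod\theta,
\]
and $v$ can be cancelled.
\end{proof}

We call $\gamma$ the \emph{norming fraction} of $F$, and $(b,\theta,\gamma)$ the \emph{scattering data} of $F$. At a zero $\lambda$ of $\theta$ we have $r_-(\lambda)=\gamma(\lambda)r_+(\lambda)$, where $\gamma(\lambda)=u(\lambda)/v(\lambda)$. So $\gamma(\lambda)$ is the classical norming constant, up to normalization. The fraction, however, keeps its meaning when $\theta$ has no zeros at all.

For $\gamma=u/v\in\GG_\theta$, put $\tilde\gamma=\tilde u/\tilde v\in\GG_{\tilde\theta}$.

\begin{lemma}\label{le:symmetries}
Suppose $F$ has scattering data $(b,\theta,\gamma)$. Then:
\begin{enumerate}
\item $(F_{n+1})$ has scattering data $(z^{-1}b,\theta,z\gamma)$;
\item $(\bar F_n)$ has scattering data $(\tilde b,\tilde\theta,\tilde\gamma)$;
\item $(F_{-n})$ has scattering data $(\tilde b^*,\tilde\theta,\tilde\gamma^{-1})$.
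\end{enumerate}
\end{lemma}

\begin{proof}
The three operations change the transform $(a,b)$ of any sequence into $(a,z^{-1}b)$, $(\tilde a,\tilde b)$ and $(\tilde a,\tilde b^*)$ respectively. For the last one, note that interchanging the diagonal entries of $2\times2$ matrices reverses products and fixes each $G_n$.

Let $[a_1,b_1]=G_0^{-1}[a_+,b_+]$ and $[a_0,b_0]=[a_-,b_-]G_0$ be the products over $n\ge1$ and over $n\le0$. Multiplying out, we find
\[
\begin{pmatrix}a_1^*&b_1\\ b_0^*&a_0^*\end{pmatrix}=M_FG_0^{-1}.
\]
As $G_0$ is constant, \eqref{eq:congruence} yields $vb_0^*\equiv ua_1^*$ and $va_0^*\equiv ub_1 \pmod\theta$. The matrices associated with the three new sequences are
\[
\begin{pmatrix}a_1^*&z^{-1}b_1\\ zb_0^*&a_0^*\end{pmatrix},\qquad
\widetilde{M_F},\qquad
\begin{pmatrix}\tilde a_0^*&\tilde b_0^*\\ \tilde b_1&\tilde a_1^*\end{pmatrix}.
\]
Their norming fractions are therefore $zu/v$, $\tilde u/\tilde v$ and $\tilde v/\tilde u$.
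\end{proof}

\section{Construction of certain invariant subspaces}

Denote by $\bS$ the set of all triples $(b,\theta,\gamma)$ such that $b$ satisfies~\eqref{eq:szego}, $\theta$ is inner with $\theta(0)>0$, and $\gamma\in\GG_\theta$. In this section we fix such a triple, as well as a representative $u/v$ of $\gamma$, and we put $a^*=\theta o_b$.

Let $\XX_b$ be the space of all $f=(f_1,f_2)^T\in H^2(\bbC^2)$ for which
\begin{equation}\label{eq:norm}
\|f\|_b^2:=\int_\bbT\langle W_b^{-1}f,f\rangle\,dm
=\int_\bbT\Big(|f_2|^2+\frac{|f_1-bf_2|^2}{1-|b|^2}\Big)\,dm
\end{equation}
is finite. Since $\det W_b=1-|b|^2$, we may use (F3) to fix an analytic matrix $M_b$ with
\[
M_bM_b^*=W_b,\qquad \det M_b=o_b.
\]

\begin{lemma}\label{le:maximal}
Multiplication by $M_b$ is a unitary operator from $H^2(\bbC^2)$ onto $\XX_b$. The space $\XX_b$ contains $o_bH^2(\bbC^2)$, as well as the columns of any analytic matrix that satisfies {\rm(M1)}.
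\end{lemma}

\begin{proof}
If $M$ satisfies (M1), then $M^*W_b^{-1}M=I$, so $M$ maps $H^2(\bbC^2)$ isometrically into $\XX_b$. For $f\in\XX_b$, the function $M_b^{-1}f=(\adj M_b)f/o_b$ is square integrable, and so it belongs to $H^2(\bbC^2)$ by (F1). Lastly, $o_bh=M_b(\adj M_b)h$.
\end{proof}

Thus multiplication by $z$ on $\XX_b$ is a shift of multiplicity two, and all the spaces $M_FH^2(\bbC^2)$ with the given $b$ are among its invariant subspaces. It plays the part of the maximal isometry in~\cite[Theorem 5.4]{MT}. The invariant subspace that corresponds to our triple is
\[
\XX(b,\theta,\gamma)=\{f\in\XX_b:\ vf_2\equiv uf_1\pmod\theta\}.
\]
As in Lemma~\ref{le:norming}, it does not depend on the representative of $\gamma$. We abbreviate it to $\XX$, and note that it contains the three columns
\begin{equation}\label{eq:three columns}
o_b\begin{pmatrix}v\\u\end{pmatrix},\qquad
o_b\begin{pmatrix}\theta\\0\end{pmatrix},\qquad
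o_b\begin{pmatrix}0\\\theta\end{pmatrix}.
\end{equation}

\begin{proposition}\label{pr:existence}
There is an analytic matrix $M$ such that $\XX=MH^2(\bbC^2)$ and such that {\rm(M1)--(M4)} and~\eqref{eq:congruence} are satisfied.
\end{proposition}

\begin{proof}
Convergence in $\XX_b$ implies convergence in $H^2(\bbC^2)$, so $\XX$ is closed. It is invariant under multiplication by $z$ and contains $\theta\XX_b$. By Lemma~\ref{le:maximal} and (F2), we have $\XX=MH^2(\bbC^2)$, where $M=M_b\Psi$ and $\Psi$ is inner. Then $M$ satisfies (M1), and it satisfies~\eqref{eq:congruence} because its columns belong to $\XX$. Also $\det M=o_b\delta$, with $\delta=\det\Psi$ inner.

We claim that $\delta$ is a constant multiple of $\theta$. Relation~\eqref{eq:congruence} says that $(-u,v)M\equiv0\pmod\theta$. Multiplying on the right by $\adj M$, we obtain $o_b\delta v\equiv0\pmod\theta$. Since $o_bv$ is coprime to $\theta$, it follows that $\theta$ divides $\delta$.

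For the opposite direction, let $K$ be an analytic matrix with columns in $\XX$. Then $K=MK'$, where $K'$ has entries in $H^2$, and so $\delta$ divides $\det K$. Taking for $K$ the first and the third column in~\eqref{eq:three columns}, we see that $\delta$ divides $v\theta$. Taking the second and the third, we see that $\delta$ divides $\theta^2$. The greatest common inner divisor of $v\theta$ and $\theta^2$ is $\theta$, and the claim is proved.

In particular $M(0)$ is invertible. Multiplying $M$ on the right by a constant unitary does not affect what has been obtained, so by (F4) we may assume (M3). Now $\det M$ and $a^*$ differ by a unimodular constant and are both positive at $0$, which gives (M2).

Finally, suppose that an inner function $\varphi$ divides both entries of $r_+$. Then $\varphi$ divides the first coordinate of every element of $\XX$. By~\eqref{eq:three columns} it divides $v$ and $\theta$, and so it is constant. The same argument, with second coordinates and with $u$ in place of $v$, applies to $r_-$. This proves (M4).
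\end{proof}

\begin{lemma}\label{le:uniqueness}
There is only one analytic matrix that satisfies {\rm(M1)--(M3)} and~\eqref{eq:congruence}.
\end{lemma}

\begin{proof}
Let $M$ be given by Proposition~\ref{pr:existence}, and let $M'$ be any matrix with the stated properties. By Lemma~\ref{le:maximal} and~\eqref{eq:congruence}, the columns of $M'$ belong to $\XX$. Hence $M'=M\Theta$, where $\Theta$ has entries in $H^2$. By (M1) $\Theta$ is unitary a.e., and by (M2) $\det\Theta=1$. Then $\Theta^*=\adj\Theta$ is analytic too, so $\Theta$ is constant. Condition (M3) and the uniqueness in (F4) imply $\Theta=I$.
\end{proof}

\section{The final result}

We can now put the two constructions together.

\begin{theorem}\label{th:main}
The map that assigns to a sequence its scattering data is a bijection from $\ell^2(\bbZ)$ onto $\bS$. If $F$ corresponds to $(b,\theta,\gamma)$, then
\begin{equation}\label{eq:plancherel}
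\sum_{n\in\bbZ}\log(1+|F_n|^2)=-\int_\bbT\log(1-|b|^2)\,dm-2\log\theta(0),
\end{equation}
and, for every $n\in\bbZ$,
\begin{equation}\label{eq:inversion}
F_n=\frac{k^{(n)}_1(0)}{\theta(0)\,o_b(0)},
\end{equation}
where $k^{(n)}$ is the element of the Hilbert space $\XX(z^{-n}b,\theta,z^n\gamma)$ that represents the functional $f\mapsto f_2(0)$.
\end{theorem}

\begin{proof}
Let $(b,\theta,\gamma)\in\bS$ and $a^*=\theta o_b$. By Theorem~\ref{th:reformulation}, the matrix in Proposition~\ref{pr:existence} is $M_F$ for some $F$ with transform $(a,b)$. By~\eqref{eq:congruence}, the norming fraction of $F$ is $\gamma$. If $F'$ has the same scattering data, then $M_{F'}=M_F$ by Lemmas~\ref{le:norming} and~\ref{le:uniqueness}, whence $F'=F$. So the map is a bijection.

Identity~\eqref{eq:plancherel} is the known first formula in~\eqref{eq:values at 0}, written in terms of $b$ and $\theta$. By Lemma~\ref{le:symmetries}(1), it suffices to prove~\eqref{eq:inversion} for $n=0$. Multiplication by $M_F$ is unitary from $H^2(\bbC^2)$ onto $\XX(b,\theta,\gamma)$, and if $f=M_Fh$, then $f_2(0)=a_-^*(0)h_2(0)$. Therefore $k^{(0)}$ is $a_-^*(0)$ times the second column of $M_F$. Using~\eqref{eq:values at 0}, we get
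\[
k_1^{(0)}(0)=a_-^*(0)\,b_+(0)=a_-^*(0)\,a_+^*(0)\,F_0=a^*(0)\,F_0. \qedhere
\]
\end{proof}

\begin{corollary}\label{co:range}
The nonlinear Fourier transform maps $\ell^2(\bbZ)$ onto $\bL$, and the preimages of $(a,b)\in\bL$ are in one-to-one correspondence with $\GG_\theta$. In particular, the preimage is unique if and only if $a^*$ is outer; otherwise there are uncountably many preimages.
\end{corollary}

\begin{example}
Take $b=0$, so that $\XX_b=H^2(\bbC^2)$, and let $\gamma$ be a constant $c\ne0$. If $P$ is the orthogonal projection of $\bbC^2$ onto the span of $(1,c)^T$, then $\XX=(P+\theta(I-P))H^2(\bbC^2)$. Consequently $k^{(0)}(0)$ is the second column of $P+\theta(0)^2(I-P)$, and
\[
F_0=\frac{1-\theta(0)^2}{\theta(0)}\cdot\frac{\bar c}{1+|c|^2}.
\]
For $\theta$ singular, this gives nonzero sequences with $b=0$ for which $a^*$ has no zeros in $\bbD$. If instead $\theta$ has a single simple zero, at $e^{-\beta}$ with $\beta>0$, then $z^n\gamma$ is the constant $e^{-\beta n}c$. For $c=1$ we recover the familiar soliton $F_n=\sinh\beta/\cosh(\beta n)$.
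\end{example}

The inverse map is continuous in the following sense.

\begin{proposition}\label{pr:continuity}
Let $F^j$ and $F$ have scattering data $(b_j,\theta_j,u_j/v_j)$ and $(b,\theta,u/v)$. Suppose that $b_j\to b$ in $L^2$, that $o_{b_j}(0)\to o_b(0)$, and that $\theta_j,u_j,v_j$ are uniformly bounded and tend pointwise in $\bbD$ to $\theta,u,v$. Then $F^j\to F$ in $\ell^2(\bbZ)$.
\end{proposition}

\begin{proof}
Put $M_j=M_{F^j}$ and $y_j=(-u_j,v_j)M_j/\theta_j$. The functions $M_j$, $y_j$, $o_{b_j}$ are analytic and uniformly bounded. Take any subsequence along which they converge weak$^*$, hence also pointwise in $\bbD$, say to $M$, $y$, $o$. Then
\[
(-u,v)M=\theta y,\qquad \det M=\theta o,\qquad o(0)=o_b(0).
\]
In particular $M$ satisfies~\eqref{eq:congruence}. It also satisfies (M3), because $M(0)$ is invertible.

For $x\in\bbC^2$ and measurable $E\subset\bbT$, weak lower semicontinuity of the norm gives
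\[
\int_E\|M^*x\|^2\,dm\le\liminf\int_E\langle W_{b_j}x,x\rangle\,dm=\int_E\langle W_bx,x\rangle\,dm .
\]
So $MM^*\le W_b$ a.e., and taking determinants we get $|o|\le|o_b|$. By (F1) and the maximum principle, $o/o_b=1$, which is (M2). Now $MM^*\le W_b$ are positive definite matrices with the same determinant, so (M1) holds as well. Lemma~\ref{le:uniqueness} shows that $M=M_F$.

It follows that $M_j(0)\to M_F(0)$, and therefore $F^j_0\to F_0$ by~\eqref{eq:values at 0}. The hypotheses are preserved by the translations in Lemma~\ref{le:symmetries}(1), so $F^j_n\to F_n$ for every $n$. By~\eqref{eq:plancherel}, the sums $\sum_n\log(1+|F^j_n|^2)$ tend to $\sum_n\log(1+|F_n|^2)$. Hence their tails are uniformly small, and convergence in $\ell^2$ follows.
\end{proof}

\section{The Ablowitz--Ladik flow}

Consider the focusing Ablowitz--Ladik equation
\begin{equation}\label{eq:AL}
i\dot F_n=(1+|F_n|^2)(F_{n+1}+F_{n-1}),\qquad n\in\bbZ.
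\end{equation}
Its right hand side is Lipschitz on bounded subsets of $\ell^2(\bbZ)$. With $p_n=\bar F_{n-1}F_n$, a solution satisfies
\begin{equation}\label{eq:conservation}
\frac{d}{dt}\log(1+|F_n|^2)=2\im(p_{n+1}-p_n).
\end{equation}
So $\prod(1+|F_n|^2)$ is conserved. As this product dominates $\|F\|^2$, each initial value in $\ell^2(\bbZ)$ gives a unique global solution in $\ell^2(\bbZ)$.

The time evolution involves $z^{-1}$, which has to be interpreted modulo $\theta$. We put
\[
w=\frac{1-\theta/\theta(0)}{z}\in H^\infty,\qquad\text{so that}\quad zw\equiv1\pmod\theta .
\]

\begin{theorem}\label{th:AL}
Let $F(t)$ be a solution of~\eqref{eq:AL} in $\ell^2(\bbZ)$, and let $(b,\theta,\gamma)$ be the scattering data of $F(0)$. Then the scattering data of $F(t)$ are
\[
\big(e^{-it(z+z^{-1})}\,b,\ \theta,\ e^{it(z+w)}\,\gamma\big).
\]
\end{theorem}

\begin{proof}
We use the zero curvature representation of~\cite{AL}, in the following form. Put $\Omega=z+z^{-1}$, $q_n=F_nz^n$, $\kappa_n=(1+|F_n|^2)^{-1/2}$, and
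\[
V_n=[i\alpha_n,\beta_n],\qquad \alpha_n=-\tfrac12\Omega-\re p_n,\qquad \beta_n=iz^n(z^{-1}F_n-F_{n-1}).
\]
The matrices $V_n$ are skew-adjoint on $\bbT$. The first row of $\kappa_n^{-1}(V_nG_n-G_nV_{n+1})$ has the entries
\begin{align*}
i(\alpha_n-\alpha_{n+1})-\beta_nq_n^*+q_n\beta_{n+1}^*&=\im(p_n-p_{n+1}),\\
i(\alpha_n+\alpha_{n+1})q_n+\beta_n-\beta_{n+1}&=-iz^n(F_{n+1}+F_{n-1})-iq_n\re(p_n+p_{n+1}).
\end{align*}
By~\eqref{eq:AL} and~\eqref{eq:conservation}, these are $\dot\kappa_n/\kappa_n$ and $\dot q_n+q_n\dot\kappa_n/\kappa_n$. Thus $\dot G_n=V_nG_n-G_nV_{n+1}$, and any finite product $\Pi=G_k\cdots G_{l-1}$ satisfies
\begin{equation}\label{eq:finite product}
\dot\Pi=V_k\Pi-\Pi V_l .
\end{equation}

Let $J=\diag(1,-1)$ and $V_\infty=-\frac i2\Omega J$. The $V_n$ are bounded uniformly in $n$, $z$ and $t$, and for each $t$ they tend to $V_\infty$, uniformly on $\bbT$, as $|n|\to\infty$. By Theorem~\ref{th:tsai} and dominated convergence, we can let $k\to-\infty$ or $l\to\infty$ in the integrated form of~\eqref{eq:finite product}. The infinite products are therefore continuously differentiable as $L^2$ valued functions of $t$, and they satisfy~\eqref{eq:finite product} with $V_\infty$ at each infinite end.

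For the product over $\bbZ$ this gives $\dot a=0$ and $\dot b=-i\Omega b$, which proves the assertions about $b$ and $\theta$. For the half lines, it shows that both $[a_+,b_+]^*$ and $[a_-,b_-]$ solve the equation $\dot X=V_\infty X-XV_0$. The first row of the former is $r_+J$ and the second row of the latter is $-r_-J$. Hence
\begin{equation}\label{eq:rows}
\dot r_\pm=r_\pm\big(\mp\tfrac i2\Omega I-JV_0J\big).
\end{equation}

The entries of $JV_0J$ are linear combinations of $z^{-1},1,z$, with coefficients continuous in $t$. Let $B(t)$ be the analytic matrix obtained from $JV_0J$ by replacing $z^{-1}$ with $w$. Multiply~\eqref{eq:rows} by $z$, pass to the quotient $H^2/\theta H^2$ in each entry, and then multiply by $w$. We obtain, in the quotient,
\[
\dot r_\pm=r_\pm\big(\mp\tfrac i2(z+w)I-B(t)\big).
\]
Write $\gamma=u/v$ and $y(t)=v\,r_-(t)-e^{it(z+w)}u\,r_+(t)$. Then, again in the quotient,
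\[
\dot y=y\big(\tfrac i2(z+w)I-B(t)\big),\qquad y(0)=0 .
\]
This is a linear equation with bounded, continuous coefficients in a Banach space, so $y(t)\equiv0\pmod\theta$ for all $t$. Since $e^{it(z+w)}$ is invertible in $H^\infty$, Lemma~\ref{le:norming} identifies the norming fraction of $F(t)$ as $e^{it(z+w)}\gamma$.
\end{proof}

Together with~\eqref{eq:inversion}, this solves~\eqref{eq:AL} by inverse scattering for arbitrary initial data in $\ell^2(\bbZ)$. It also separates the radiation from the solitons. Indeed, to a sequence with data $(b,\theta,\gamma)$ we may associate the two sequences with data $(b,1,1)$ and $(0,\theta,\gamma)$. By Theorem~\ref{th:main}, this identifies $\ell^2(\bbZ)$ with the product of the set of sequences for which $a^*$ is outer and the set of sequences for which $b=0$. The identification commutes with the flow, and the quantity $\sum\log(1+|F_n|^2)$ is additive with respect to it.

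\section{Freedom in the choice of $F$}

By Corollary~\ref{co:range}, the size of a fiber depends only on $\theta$. For Blaschke products the group $\GG_\theta$ has an elementary description.

\begin{proposition}\label{pr:blaschke}
Let $\theta$ be a Blaschke product whose distinct zeros $\lambda_1,\lambda_2,\dots$ have multiplicities $m_1,m_2,\dots$. Associate to $u/v\in\GG_\theta$ the Taylor polynomials of order $m_j-1$ of the quotient $u/v$ at the points $\lambda_j$. This is a bijection from $\GG_\theta$ onto the set of all families of polynomials $(P_j)$ with $\deg P_j<m_j$ and $P_j(\lambda_j)\ne0$.
\end{proposition}

\begin{proof}
A function in $H^\infty$ is coprime to $\theta$ if and only if it vanishes at no $\lambda_j$. It is divisible by $\theta$ if and only if it vanishes to order at least $m_j$ at each $\lambda_j$. So the map is well defined and injective.

Given $(P_j)$, let $\theta_j$ be the Blaschke product obtained from $\theta$ by removing all the factors that vanish at $\lambda_j$. Put
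\[
\epsilon_j=\frac{2^{-j}}{1+\|P_j\|_\infty},\qquad v=\sum_j\epsilon_j\theta_j,\qquad u=\sum_j\epsilon_jP_j\theta_j .
\]
Both series converge in $H^\infty$, and all their terms except the $j$th vanish to order at least $m_j$ at $\lambda_j$. Hence $u$ and $v$ do not vanish at $\lambda_j$, and the Taylor polynomial of $u/v$ there is $P_j$.
\end{proof}

It is worth stating the case of simple zeros separately. Choose any $b$ satisfying~\eqref{eq:szego}, any Blaschke sequence of distinct nonzero points $\lambda_j$, and any nonzero numbers $c_j$. Then there is exactly one $F\in\ell^2(\bbZ)$ with this $b$, for which $\theta$ is the Blaschke product with zeros $\lambda_j$ and the norming constants are $c_j$. The $c_j$ are subject to no growth condition. By Proposition~\ref{pr:continuity}, $F$ is the limit in $\ell^2$ of the sequences obtained by keeping only the first $N$ zeros.

The freedom is much reduced if we ask that $F$ be real and even. Let us call an inner function $\varphi$ \emph{symmetric} if $\tilde\varphi=\varphi$ and $\varphi(0)>0$.

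\begin{theorem}\label{th:even}
A pair $(a,b)\in\bL$ is the transform of a real even sequence in $\ell^2(\bbZ)$ if and only if $b=\tilde b=b^*$ and $\theta$ is symmetric. In this case such sequences correspond bijectively to the ordered factorizations $\theta=\theta_1\theta_2$ into coprime symmetric inner functions, their norming fractions being
\begin{equation}\label{eq:even}
\gamma=\frac{\theta_2-\theta_1}{\theta_2+\theta_1}.
\end{equation}
\end{theorem}

\begin{proof}
By Theorem~\ref{th:main} and Lemma~\ref{le:symmetries}, $F$ is real and even if and only if
\[
b=\tilde b=b^*,\qquad \theta=\tilde\theta,\qquad \gamma=\tilde\gamma,\qquad \gamma^2=1.
\]
The last two conditions are satisfied by $\gamma=1$, which proves the first assertion.

Suppose $\gamma=u/v$ and $\gamma^2=1$, so that $\theta$ divides $(u-v)(u+v)$. Let $\theta_1$ be the greatest common inner divisor of $\theta$ and $u-v$, and $\theta_2$ that of $\theta$ and $u+v$, both taken positive at $0$. They depend only on $\gamma$. They are coprime, since $v$ is coprime to $\theta$; so $\theta_1\theta_2$ divides $\theta$. On the other hand $\theta$ divides $\theta_1\theta_2$, and thus $\theta=\theta_1\theta_2$. A common inner divisor of $\theta$ and $\theta_2\pm\theta_1$ divides $\theta_1^2$ and $\theta_2^2$, so the right hand side of~\eqref{eq:even} belongs to $\GG_\theta$. It is equal to $\gamma$, because
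\[
u(\theta_2+\theta_1)-v(\theta_2-\theta_1)=\theta_2(u-v)+\theta_1(u+v)\equiv0\pmod\theta .
\]

Conversely, let $\theta=\theta_1\theta_2$ with coprime inner factors, positive at $0$. For $u=\theta_2-\theta_1$ and $v=\theta_2+\theta_1$ we have $u-v=-2\theta_1$ and $u+v=2\theta_2$. So $(u/v)^2=1$, and the above procedure returns $\theta_1$ and $\theta_2$. Finally, when $\theta=\tilde\theta$ the fraction $\tilde\gamma$ corresponds to $(\tilde\theta_1,\tilde\theta_2)$. Hence $\gamma=\tilde\gamma$ if and only if both factors are symmetric.
\end{proof}

In symmetric quantum signal processing, the phase factors $\psi_k\in(-\pi/2,\pi/2)$ are encoded by $F_n=i\tan\psi_{|n|}$, and the target function by $b$; see~\cite{AMT}. Multiplying $F$ by $i$ multiplies $b$ by $i$ and leaves $a$ unchanged. Theorem~\ref{th:even} therefore lists all the square summable phase sequences for a given target that satisfies the Szeg\H{o} condition: there is one for each ordered pair of coprime symmetric inner functions. The pair $(1,1)$ gives the solution constructed in~\cite{ALMTW}. The solutions of finite length, for polynomial targets, were classified in~\cite{WDL}.

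The description of the fibers says nothing directly about decay beyond square summability. Sufficient conditions for $F\in\ell^1(\bbZ)$ are obtained in~\cite{Mn} when $\theta=1$, but we do not know the answer in general.

\smallskip
{\bf Question:} Which triples in $\bS$ are the scattering data of sequences in $\ell^1(\bbZ)$?

\end{document}
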